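\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\mbA}{\mathbb{A}}
\newcommand{\mbF}{\mathbb{F}}
\newcommand{\mbQ}{\mathbb{Q}}
\newcommand{\mbR}{\mathbb{R}}
\newcommand{\mbZ}{\mathbb{Z}}
\newcommand{\mcA}{\mathcal{A}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\hA}{\widehat{\mathcal{A}}}
\newcommand{\bir}{\dashrightarrow}
\newcommand{\ve}{\varepsilon}
\newcommand{\vphi}{\varphi}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\wind}{wind}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
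\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Termination with scaling in positive characteristic]{On the Termination of the MMP with Scaling in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the minimal model program with scaling of a very general ample divisor terminates for projective klt pairs $(X,B)$ of any dimension over an algebraically closed field of any characteristic $p>0$. Only the initial pair is required to have a log resolution, and no positivity is asked of $B$ or of $K_X+B$.
\end{abstract}

\maketitle
\tableofcontents

\part{Introduction}

\section{Introduction}
To reach a minimal model or a Mori fiber space by the Minimal Model Program (MMP) one has to solve two separate problems:
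\begin{enumerate}
\item the steps of the program, namely contractions and flips, must exist;
\item a suitably chosen sequence of steps must stop.
\end{enumerate}
Work on abundance rests on both. For example, Das and Ou \cite{DO24} begin their study of log abundance for K\"ahler $3$-folds by proving termination and setting up the MMP with scaling.

In characteristic $0$ the second problem now has an answer in all dimensions. The MMP with ample scaling terminates for klt pairs with big boundary by \cite{BCHM10}. Recent preprints give minimal models without any bigness assumption \cite{OAI26a}, and treat termination with scaling and abundance for compact K\"ahler spaces \cite{OAI26b, HWa26, HL26}. In characteristic $p$ much less is known. The MMP is established for $3$-folds when $p>3$ \cite{HX15, Bir16, BW17, HW22}, and in some relative settings for $4$-folds \cite{HW23}. To our knowledge, termination with scaling has been open in higher dimensions, even if the existence of all the steps is granted. We prove the following.

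\begin{theorem}\label{thm:main}
Let $k$ be an algebraically closed field of characteristic $p>0$. Let $(X,B)$ be a projective $\mbQ$-factorial klt pair over $k$ which has a log resolution, where $B$ is an $\mbR$-divisor. Let $H$ be an ample $\mbR$-divisor such that $K_X+B+H$ is nef. Then:
\begin{enumerate}
\item In every $(K_X+B)$-MMP with scaling of $H$, the scaling numbers take only finitely many values.
\item If the class of $H$ is very general, that is, outside a countable union of hyperplanes of $N^1(X)_{\mbR}$, then every $(K_X+B)$-MMP with scaling of $H$ terminates.
\end{enumerate}
\end{theorem}

The MMP with scaling is recalled in Definition \ref{def:basic}. We do not assume that the later models have resolutions. In particular, the theorem applies to every smooth projective variety. It reduces the existence of minimal models to problem (1) above.

\begin{corollary}\label{cor:main}
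Let $(X,B)$ be as in Theorem \ref{thm:main}. Suppose that the extremal rays, contractions and flips needed to run a $(K_X+B)$-MMP with ample scaling exist. Then $(X,B)$ has a minimal model or a Mori fiber space.
\end{corollary}

The outline of the argument is borrowed from characteristic $0$, where it is due to OpenAI; we follow its presentation by Hacon and Wang \cite[\S 1.1]{HWa26}. On valuations of bounded log discrepancy, the asymptotic order of vanishing of a pseudo-effective divisor has only countably many limit values. An infinite MMP should produce uncountably many. The first half carries over to characteristic $p$ if one uses test ideals as in \cite{Mus13}. The second half rests, in characteristic $0$, on a theorem about cyclic group actions on klt germs \cite[Theorem 4.1]{HWa26}, which is not available in characteristic $p$.

Most of this article is devoted to a substitute, Theorem \ref{thm:fractional}. It attaches to every flip a supply of valuations with log discrepancy at most $\dim X+2$ and with prescribed fractional orders along Weil divisors. We obtain them by a local form of bend-and-break. Frobenius, used in the spirit of \cite{Mor79}, produces formal discs on the two sides of the flip which share their center. We glue the discs into an annulus, deform the annulus, and let it break into two arcs. The dimension counts are made on a version of Drinfeld's finite-dimensional model for arcs \cite{Dri02}.

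\begin{remark}\label{rmk:missing}
We do not prove that contractions or flips exist in characteristic $p$, and we do not prove that arbitrary sequences of flips terminate. For a special $H$, Theorem \ref{thm:main}(1) leaves open the possibility of infinitely many flips with one and the same scaling number.
\end{remark}

\section{Preliminaries}
Throughout, $k$ is algebraically closed of characteristic $p>0$, and $O=k[[\pi]]$. Log resolutions are projective.

\begin{definition}\label{def:basic}
\begin{enumerate}[label=(\roman*)]
\item An \emph{integral valuation} of $k(X)$ is either the trivial valuation or $v=q\ord_E$, where $E$ is a divisor over $X$ and $q$ is a positive integer. For a nonzero rational top form $\omega$ put $A_\omega(v)=q(1+\ord_E\omega)\in\mbZ$, and $A_\omega(v)=0$ if $v$ is trivial. If $v$ has a center on $X$, its \emph{log discrepancy} is
\[
A_{X,B}(v)=A_\omega(v)-v(\Div_X\omega+B).
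\]
We write $A_X$ when $B=0$.

\item A normal projective variety $X$ with $K_X$ $\mbQ$-Cartier is \emph{uniformly klt} if for every $g\in k(X)^*$ there is a $c>0$ such that $v(g)\le cA_X(v)$ for all integral valuations $v$. Such a variety is klt.

\item The \emph{contraction} of an extremal ray $R$ of a projective $\mbQ$-factorial variety $X$ is a morphism $f:X\to Z$ as in the contraction theorem \cite[Theorem 3.7]{KM98}. That is, $Z$ is projective, $f_*\mcO_X=\mcO_Z$, the contracted curves are those in $R$, and every $\mbQ$-divisor $G$ with $G\cdot R=0$ is $\mbQ$-linearly equivalent to a pullback from $Z$.

\item A \emph{$(K_X+B)$-MMP with scaling of $H$} is a sequence
\[
X=X_0\bir X_1\bir X_2\bir\cdots
\]
of divisorial contractions and flips of extremal rays $R_i$ with the following properties. Write $G_i$ for the pushforward to $X_i$ of a divisor $G$ on $X$. Let the \emph{scaling number} $\lambda_i$ be the least $\lambda\ge 0$ such that $K_{X_i}+B_i+\lambda H_i$ is nef. Then
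\[
(K_{X_i}+B_i)\cdot R_i<0,\qquad (K_{X_i}+B_i+\lambda_iH_i)\cdot R_i=0.
\]
The $X_i$ are projective and $\mbQ$-factorial, and $\lambda_0\ge\lambda_1\ge\cdots$.
\end{enumerate}
\end{definition}

\noindent\textbf{Test ideals.} Let $W$ be a smooth projective $n$-fold and $\Delta\ge0$ an $\mbR$-divisor. The test ideal $\tau(\Delta)$ is the stable value of $\mcO_W(-\lceil q\Delta\rceil)^{[1/q]}$ for large powers $q$ of $p$; see \cite{BMS08}. We use three standard facts.
\begin{enumerate}[label=(T\arabic*)]
\item $v(\Delta)-A_W(v)\le v(\tau(\Delta))\le v(\Delta)$ for every integral valuation $v$. The first inequality is the inclusion of the test ideal in the multiplier ideal \cite{HY03}. The second follows from $\mcO_W(-\lceil q\Delta\rceil)\subseteq\tau(\Delta)^{[q]}$.
\item $\tau(\ve\Delta)=\mcO_W$ for small $\ve>0$. By (T1), $v(\Delta)\le \ve^{-1}A_W(v)$ for all $v$.
\item If $L$ is very ample, $N$ is Cartier and $N-K_W-\Delta-nL$ is ample, then $\tau(\Delta)\otimes\mcO_W(N)$ is globally generated (cf.\ \cite{Mus13}). Indeed, it is a quotient of the Frobenius pushforward of $\mcO_W(K_W+q(N-K_W)-\lceil q\Delta\rceil)$, which is $0$-regular for $q\gg0$ by Fujita vanishing.
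\end{enumerate}

\begin{lemma}\label{lem:uniform}
Let $W\to X$ be a log resolution of a projective $\mbQ$-factorial klt pair $(X,B)$. There is an $\ve>0$ such that every model $X_i$ of a $(K_X+B)$-MMP satisfies
\[
A_{X_i}\ge A_{X_i,B_i}\ge A_{X,B}\ge\ve A_W.
\]
In particular, every $X_i$ is uniformly klt.
\end{lemma}

\begin{proof}
The middle inequality is the negativity lemma. Let $K_W+B_W$ be the pullback of $K_X+B$, and choose $\ve\in(0,1)$ so that the coefficients of $B_W$ are at most $1-\ve$. Since $(W,\Supp B_W)$ is lc, $v(B_W)\le(1-\ve)A_W(v)$, which is the last inequality. The final assertion follows from (T2), applied to the divisor of zeros of $g$ on $W$.
\end{proof}

Let $K\supseteq k$ be a field and $x\in K[[\zeta]]^n$. The \emph{codimension} of $x$ is the limit of the non-decreasing sequence $n\mu-\trdeg_k(x\bmod \zeta^\mu)$, where the transcendence degree is that of the field generated by the coefficients.

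\begin{lemma}\label{lem:arcs}
Let $x=(x_1,\dots,x_n):Y\to\mbA^n$ be a generically \'etale morphism of varieties. Let $\alpha:\Spec K[[\zeta]]\to Y$ be a dominant arc such that $x\circ\alpha$ has finite codimension $c$. Then $v=\ord_\alpha$ is an integral valuation and $A_{dx}(v)\le c$, where $dx=dx_1\wedge\dots\wedge dx_n$.
\end{lemma}

\begin{proof}
Let $h:Y'\to\mbA^n$ be generically \'etale, with $Y'$ smooth. Suppose that $x\circ\alpha$ lifts to an arc of $Y'$ along which the Jacobian of $h$ has order $j$ and a smooth, possibly empty, divisor $E$ has order $q$. We claim that $c\ge j+q$; cf.\ \cite[Lemma 3.4]{DL99}. For $\mu>2j+q$, the jets modulo $\zeta^\mu$ with these two orders form a set of dimension at most $n\mu-q$. Perturbing such a jet by $\zeta^{\mu-j}\xi$, where $dh(\xi)\equiv0 \bmod\zeta^j$, changes neither the orders nor its image under $h$. These perturbations form a space of dimension $j$, and the claim follows.

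Now blow up the center of $v|_{k(x)}$ on $\mbA^n$ repeatedly, shrinking each time so that the center is smooth. While the center has codimension at least $2$, each blow-up increases $j$. By the claim this must stop. Hence $v|_{k(x)}$ is trivial or divisorial, and so is $v$. If $v=q\ord_E$, apply the claim to a smooth model $Y'$ of $k(Y)$ containing the generic point of $E$.
\end{proof}

We also need the following form of Hensel's lemma.

\begin{lemma}[{\cite[Lemme 1]{Elk73}; see also \cite[\S5.4]{GR03}}]\label{lem:elkik}
Let $Z\subseteq\mbA^N$ be a variety with ideal $I$. There is an ideal $\mathfrak h$ of polynomials, with $V(\mathfrak h)\cap Z=Z_{\mathrm{sing}}$, which has the following property. Let $S$ be a $\pi$-adically complete and $\pi$-torsion free Noetherian $O$-algebra. Let $a\in S^N$ satisfy $\pi^h\in\mathfrak h(a)S$ and $I(a)\subseteq\pi^LS$, where $L>2h$. Then some point of $Z(S)$ is congruent to $a$ modulo $\pi^{L-h}$.
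\end{lemma}

\part{Formal curves near a flip}

\section{The space of formal curves}\label{sec:model}
In this section we construct a finite-dimensional parameter space for maps from formal curves to a klt variety, and we estimate dimensions in it from both sides. We work under the following hypothesis.

\begin{assumption}\label{asmp}
\emph{The target.} $Y$ is an affine klt variety of dimension $n$ with $K_Y\sim_{\mbQ}0$, and $Y^\circ\subseteq Y$ is a smooth dense open subset. We fix an embedding $Y\subseteq\mbA^n\times\mbA^c$ with coordinates $(x,y)$, and polynomials $F=(F_1,\dots,F_c)$ vanishing on $Y$, such that $J=\det(\partial F/\partial y)$ satisfies
\begin{equation}\label{eqn:chart}
\emptyset\ne V(F)\setminus V(J)\subseteq Y^\circ .
\end{equation}
The divisor $R=\Div_Y(dx)$ is effective, is supported in $V(J)$, and has a principal multiple.

\emph{The source.} $T$ is a $k$-scheme of finite type, and $\mcA$ is a free $\mcO_T[t]$-algebra of rank $d$ whose discriminant is nonzero over every point of $T$. The curves $\Gamma_\tau=\Spec\mcA_\tau$ are thus reduced. We fix an upper bound $\delta$ for the colength of $\mcA_\tau$ in its normalization, $\tau\in T(k)$. Half the degree of the discriminant is such a bound.
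\end{assumption}

We can always arrange \eqref{eqn:chart}. We can moreover require that $J$ vanish on a given proper closed subset of $Y$, and be nonzero at finitely many given points of $Y^\circ$ outside that subset. To see this, take general linear coordinates with $c\ge1$ and general equations $F$. Then replace $F_1$ by $g^2F_1$, where $g$ is nonzero at the given points and vanishes on the given subset, on $Y\setminus Y^\circ$, and on the other components of $V(F)$.

\begin{definition}
Let $\Lambda$ be a Noetherian $k$-algebra, $\tau\in T(\Lambda)$, and $P\in t\Lambda[t]$ monic of degree $e$. Write $\hA$ for the $P$-adic completion of $\mcA_\tau$. A \emph{formal curve of degree $e$ over $\Lambda$} is a triple $(\tau,P,\gamma)$, where $\gamma=(x,y):\Spec\hA\to Y$ is a $k$-morphism such that
\begin{equation}\label{eqn:norm}
\Nm(\gamma^*J)=(P/t)\cdot(\text{unit})
\end{equation}
in the $P$-adic completion of $\Lambda[t]$. Its \emph{truncation} is $(\tau,\,P,\,x\bmod P^3,\,y\bmod P^2)$.
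\end{definition}

Note that $\gamma^*J$ divides $P$. Suppose that $\Lambda$ is a complete DVR. By Weierstrass preparation, any morphism $\Spec(\mcA_\tau\otimes_{\Lambda[t]}\Lambda[[t]])\to Y$ for which $J$ is nonzero on every branch of the special fiber is a formal curve, with $P$ reducing to $t^e$. In particular we can restrict any formal curve over $\Lambda$ to $\mcA_\tau\otimes_{\Lambda[t]}\Lambda[[t]]$. We call this its \emph{localization at $t=0$}. The degree of the localization is the order at $t=0$ of the reduction of $P$.

\begin{lemma}\label{lem:flat}
If $\vphi\in\hA$ divides a power of $P$, then $\vphi$ is a non-zero divisor and $\hA/\vphi$ is a finite locally free $\Lambda$-module.
\end{lemma}

\begin{proof}
Both $\hA$ and $\hA/P^N$ are flat over $\Lambda$. So $P^N$, and hence $\vphi$, acts injectively on $\hA\otimes_\Lambda V$ for every $\Lambda$-module $V$. Thus the finite module $\hA/\vphi$ is flat.
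\end{proof}

The next lemma is Drinfeld's argument \cite{Dri02}.

\begin{lemma}\label{lem:model}
The truncations of formal curves of degree $e$ are the points of a $k$-scheme $M=M^e$ of finite type. Given a point of $M(\Lambda)$, every lift of $x$ to $\hA^n$ belongs to a unique formal curve with this truncation.
\end{lemma}

\begin{proof}
Condition \eqref{eqn:norm} depends only on $(x,y)$ modulo $P^2$, and it is locally closed. Assume that it holds, and lift $x$ and $y$ to $\hA$. Consider the condition
\begin{equation}\label{eqn:lift}
\adj(\partial F/\partial y)\cdot F(x,y)=P^2Jw\quad\text{for some }w\in\hA^c .
\end{equation}
It implies $F(x,y)\in P^2\hA^c$. Since $J$ divides $P$, Taylor's formula shows that it does not depend on the lifts. So it holds for truncations of formal curves. It is a closed condition by Lemma \ref{lem:flat}.

Conversely, assume \eqref{eqn:lift}. Multiply the equation $F(x,y+P^2z)=0$ by the adjugate matrix and divide by $P^2J$. We get the equivalent equation $w+z+(P^2/J)\,Q(z)=0$, where $Q$ is a vector of polynomials. As $P^2/J\in P\hA$, it has a unique solution $z$. The resulting map lands in $Y$, because by \eqref{eqn:chart} a power of the non-zero divisor $J$ multiplies the ideal of $Y$ into $(F)$.
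\end{proof}

Let $M^\circ\subseteq M$ be the open subset of formal curves that land in $Y^\circ$, and let $\overline{M^\circ}$ be its closure. For a formal curve over an algebraically closed field, a \emph{branch} is a point $\beta$ of the normalization of $\Gamma_\tau$ lying over a root of $P$.

\begin{lemma}\label{lem:orders}
Let $\vphi$ be a regular function on $Y$ whose zeros lie in $V(J)$.
\begin{enumerate}
\item The order $\ord_\beta\gamma^*\vphi$ depends only on the truncation. It is constant on irreducible families in which $(\tau,P)$ is fixed.
\item The total order $\sum_\beta\ord_\beta\gamma^*\vphi$ is locally constant on $M$.
\item Suppose that $\Div\vphi=rG$ for an integral Weil divisor $G$. For a formal curve in $\overline{M^\circ}$ and a branch $\beta$ at a smooth point of $\Gamma_\tau$, the order $\ord_\beta\gamma^*\vphi$ is divisible by $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
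The function $\vphi$ divides a power of $J$, so $\gamma^*\vphi$ divides a power of $P$.

(1) Consider a family over a domain $\Lambda$ with $(\tau,P)$ fixed, and let $\zeta$ be a parameter at $\beta$. The image of $\vphi$ in $\Lambda[[\zeta]]$ divides a power of $\zeta$, so it is a power of $\zeta$ times a unit. This proves the second assertion. It also proves the first, since two lifts of $x$ are joined by a line.

(2) The total order is the rank of $\hA/\gamma^*\vphi$. Apply Lemma \ref{lem:flat}.

(3) The divisor $G$ is Cartier on $Y^\circ$. So for a curve in $M^\circ$ all local lengths of $\hA/\gamma^*\vphi$ are divisible by $r$. In a finite flat family, each local length in a special geometric fiber is a sum of local lengths in the generic geometric fiber.
\end{proof}

Write $rR=\Div\vphi_R$, and put
\[
\deg R=\frac1r\sum_\beta\ord_\beta\gamma^*\vphi_R,\qquad \chi=3ned-\deg R .
\]
Both are locally constant functions on $M$.

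\begin{proposition}\label{pro:lower}
If every component of $T$ has dimension at least $a$, then every component of $M^\circ$ has dimension at least $\chi+a$.
\end{proposition}

\begin{proof}
The triples $(\tau,P,\bar\gamma)$, with $\bar\gamma:\Spec\mcA_\tau/P^3\to Y^\circ$, form a scheme that is smooth of relative dimension $3ned$ over $T\times\mbA^{e-1}$. Condition \eqref{eqn:norm} consists of $e-1$ equations and an open condition. So every component of the locus $M'$ which it defines has dimension at least $3ned+a$.

Since $Y^\circ$ is smooth, each point of $M'$ lifts to a formal curve. Thus truncation maps $M'$ onto $M^\circ$. The fiber over the truncation of $\gamma$ is the kernel of $dx:\gamma^*T_Y\to\hA^n$ modulo $P$. By Cramer's rule the cokernel of $dx$ is killed by $J$, hence by $P$. So the dimension of the fiber is the length of this cokernel. That length is the colength of the determinant \cite[Lemma A.2.6]{Ful98}, which is $\deg R$.
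\end{proof}

\begin{proposition}\label{pro:upper}
Let $V\subseteq\overline{M^\circ}$ be closed and irreducible, and let $T_V$ be its image in $T$. Let $(\tau,P)$ be a general closed point of the image of $V$ in $T\times\mbA^{e-1}$. Then there are a closed point $(\tau,P,\gamma)\in V$ and integral valuations $v_\beta$ centered on $Y$, one for each branch, such that
\[
\sum_{\beta\text{ over }t=0}A_Y(v_\beta)\le\chi+\dim T_V+(n+1)\delta-\dim V ,
\]
and $v_\beta(\vphi)=\ord_\beta\gamma^*\vphi$ for every $\vphi$ as in Lemma \ref{lem:orders}.
\end{proposition}

\begin{proof}
Let $\rho$ be the number of distinct nonzero roots of $P$. The image of $V$ in $T\times\mbA^{e-1}$ has dimension at most $\dim T_V+\rho$. So the fiber over $(\tau,P)$ has a component $V'$ with
\begin{equation}\label{eqn:fiber}
\dim V'\ge\dim V-\dim T_V-\rho .
\end{equation}
Let $(\tau,P,\gamma)$ be any closed point of $V'$. The map $x\bmod P^3$ has finite fibers on $V'$. Indeed, fix a lift of $x$; by \eqref{eqn:chart}, on each branch there are only finitely many solutions $y$ with $J\ne0$.

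Lift the generic point of $V'$ to a formal curve with $x=x_0+P^3\xi$, where the coefficients of $\xi$ in a topological basis of $\hA^n$ are new indeterminates. On each branch $\beta$ this gives an arc $\alpha_\beta$ of $Y$, which is dominant because $\xi$ is free. Let $c_\beta$ be the codimension of $x\circ\alpha_\beta$. For $\mu\ge3$ we have
\[
\trdeg_k(x\bmod P^\mu)=\dim V'+n(\mu-3)ed .
\]
The map from $\hA/P^\mu$ to the normalization modulo $P^\mu$ has a kernel of dimension at most $\delta$, and $\sum_\beta\ord_\beta P=ed$. It follows that $\sum_\beta c_\beta\le 3ned+n\delta-\dim V'$.

By Lemma \ref{lem:arcs}, $v_\beta=\ord_{\alpha_\beta}$ is an integral valuation and $A_Y(v_\beta)+v_\beta(R)\le c_\beta$. By Lemma \ref{lem:orders}(1), $v_\beta(\vphi)=\ord_\beta\gamma^*\vphi$, and in particular $\sum v_\beta(R)=\deg R$. Hence
\begin{equation}\label{eqn:all}
\sum_{\text{all }\beta}A_Y(v_\beta)\le\chi+n\delta-\dim V' .
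\end{equation}

All terms on the left are non-negative. Over each nonzero root of $P$ there is a branch $\beta$ with $v_\beta(J)>0$, and then $A_Y(v_\beta)>0$. For all but at most $\delta$ of these roots, $\beta$ lies at a smooth point of $\Gamma_\tau$. In that case $v_\beta(R)\in\mbZ$ by Lemma \ref{lem:orders}(3), so $A_Y(v_\beta)$ is a positive integer. Thus the nonzero roots contribute at least $\rho-\delta$ to \eqref{eqn:all}. Together with \eqref{eqn:fiber} this proves the inequality.
\end{proof}

\section{Discs on the two sides of a flip}\label{sec:discs}
In this section and the next, $X^-\to Z\leftarrow X^+$ is a flip of projective $\mbQ$-factorial $n$-folds as in Definition \ref{def:basic}, and $X^-$ and $X^+$ are uniformly klt. Let $U$ be the smooth locus of $Z$. It is also an open subset of $X^\pm$, with complement of codimension at least $2$. Fix a flipping curve $C\subseteq X^-$, and let $z\in Z\setminus U$ be its image.

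\begin{proposition}\label{pro:discs}
There are morphisms $\gamma^\pm:\Spec O[[t]]\to X^\pm$ such that
\begin{enumerate}
\item the closed point is mapped to a point over $z$, and all other points are mapped into $U$;
\item the restrictions of $\gamma^-$ and $\gamma^+$ to $\{t=0\}$ agree as maps to $Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1:} \emph{Curves of higher genus.}
Choose a closed point over $z$ in the closure of $U$ in $X^-\times_ZX^+$. Let $Y^\pm\subseteq X^\pm$ be affine neighborhoods of its two images, with $K_{Y^\pm}\sim_\mbQ0$, lying over an affine neighborhood of $z$. Put $(Y^\pm)^\circ=Y^\pm\cap U$, and choose equations as in \eqref{eqn:chart}. We drop the signs when a construction is made on both sides.

Choose a finite and generically \'etale morphism $\nu:Y\to\mbA^n$. Let $\Theta\subset\mbA^n$ be a hypersurface which contains $\nu(V(J)\cap Y)$ and outside which $\nu$ is \'etale. Take an arc $\alpha:\Spec O\to X^-\times_ZX^+$ through our point whose generic point lies in $U$ and is mapped outside $\Theta$ on both sides.

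The set $\nu(Y\setminus Y^\circ)$ has codimension at least $2$. So for general $a\in k^n$, the line
\[
\Spec O[t]\to\mbA^n,\qquad t\mapsto\nu(\alpha)+ta,
\]
misses this set over $O[1/\pi]$, and its special fiber is not contained in $\Theta$. Let $\Gamma$ be the normalization of $\Spec O[t]$ in the fiber of $\nu$ over the generic point of this line. It is a normal surface, finite over $O[t]$, so its coordinate ring is a projective, hence free, $O[t]$-module. It has the following properties:
\begin{itemize}
\item its discriminant is nonzero modulo $\pi$ and nonzero at $t=0$;
\item there is a morphism $\phi:\Gamma\to Y$ which maps the generic fiber into $Y^\circ$, and $\phi^*J$ is nonzero on every component of the special fiber;
\item there is a section $o:\Spec O\to\Gamma$ over $t=0$ with $\phi\circ o=\alpha$.
\end{itemize}

Let $T$ be the scheme which parametrizes the commutative algebra structures on a free $\mcO[t]$-module of the same rank, with nonzero discriminant and with a section $o$ over $t=0$. Here we bound the degrees in $t$ of the structure constants and of the unit by those occurring for $\Gamma$. Then $T$ is of finite type and \emph{is defined over $\mbF_p$}.

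\medskip
\textbf{Step 2:} \emph{The space of pairs.}
We now have schemes $T^\pm$ and $M_\pm^{e}$. Let $s$ be the function on $T^-\times T^+$ given by the product of the two discriminants at $t=0$. Since $t$ divides $P$, evaluation at $o$ is a morphism $M_\pm^e\to Y^\pm$. For $\mathbf e=(e^-,e^+)$, let
\[
N^\circ_{\mathbf e}\subseteq (M_-^{e^-})^\circ\times(M_+^{e^+})^\circ
\]
be the locus where the two evaluations agree in $U$. Let $N_{\mathbf e}$ be its reduced closure in $M_-^{e^-}\times M_+^{e^+}$. As $U$ is smooth, Proposition \ref{pro:lower} shows that each component of $N_{\mathbf e}$ has dimension at least $\chi^-+\chi^+-n$.

Evaluation gives a morphism $N_{\mathbf e}\to Z$. Let $\mathfrak b$ be the pullback of the ideal of $z$. It is generated by $r$ elements, where $r$ does not depend on $\mathbf e$.

\begin{claim}\label{clm:exact}
For some $\mathbf e$, there is a point of $V(\mathfrak b)\subseteq N_{\mathbf e}$ at which $s\ne0$.
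\end{claim}

We first deduce the proposition from the claim. Choose a morphism $\Spec O\to N_{\mathbf e}$ whose closed point is as in the claim and whose generic point lies in $N_{\mathbf e}^\circ$. Lift it to two formal curves over $O$, and localize them at $t=0$. Since $s$ is a unit, the sources are \'etale over $O[[t]]$. Let $\gamma^\pm$ be the restrictions to the components containing $o$. Condition (2) holds, and the closed point lies over $z$. Any other point has $J\neq0$ or lies in the generic fiber over a root of $P$, so it is mapped into $U$.

\medskip
\textbf{Step 3:} \emph{A bound in small codimension.}
Let $V$ be an irreducible closed subset of codimension at most $r$ in a component of some $N_{\mathbf e}$. Let $V^\pm$ be the closures of its two projections. Then
\[
\dim V^-+\dim V^+\ge\chi^-+\chi^+-n-r .
\]
Apply Proposition \ref{pro:upper} to $V^-$ and $V^+$ and add the two inequalities. The terms $\chi^\pm$ cancel, so on each side $\sum A_Y(v_\beta)$, taken over the branches above $t=0$, is bounded independently of $\mathbf e$ and $V$. Now $\ord_{t=0}P=1+\sum v_\beta(J)$, and $X^\pm$ is uniformly klt. Hence there is an $e_0$, independent of $\mathbf e$ and $V$, such that
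\begin{equation}\label{eqn:e0}
\ord_{t=0}P^\pm\le e_0\quad\text{at the generic point of }V .
\end{equation}

\medskip
\textbf{Step 4:} \emph{Proof of Claim \ref{clm:exact}.}
Suppose that the claim is false. By the Nullstellensatz there is an $m$ such that
\begin{equation}\label{eqn:null}
s^m\in\mathfrak b\quad\text{on }N_{\mathbf e}\text{ whenever }e^-,e^+\le e_0 .
\end{equation}

Let $q$ be a power of $p$, and let $O_q$ be the ring $O$ with the $k$-algebra structure $c\mapsto c^q$. Since $T$ is defined over $\mbF_p$, the same pointed curve $(\Gamma,o)$ is an $O_q$-point of $T$. The composite of $\phi$ with the absolute $q$-th power Frobenius of $\Gamma$ is a $k$-morphism for this new structure. Restricting it to the completion at $t=0$ on both sides, we get an $O_q$-point of some $N_{\mathbf e}$, with generic point in $N^\circ_{\mathbf e}$. At this point $\ord_\pi\mathfrak b\ge q$, while $\ord_\pi s$ is finite and independent of $q$. Fix $q>m\ord_\pi s$, and let $N$ be a component of $N_{\mathbf e}$ containing the point.

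On $N$, the ideal $\mathfrak b$ is nonzero and $s^m$ is not in its integral closure. So there is a prime divisor $E$ on the normalized blow-up of $\mathfrak b$ with
\[
m\ord_Es<\ord_E\mathfrak b .
\]
The fibers of this blow-up have dimension at most $r-1$. Hence the center $V$ of $E$ has codimension at most $r$ in $N$. Let $\Lambda$ be the completed local ring of $E$. Lift $\Spec\Lambda\to N$ to two formal curves, and localize them at $t=0$. This changes neither $s$ nor the evaluation at $o$, and the generic fibers still land in $U$. By \eqref{eqn:e0} we obtain a $\Lambda$-point of $N_{\mathbf e'}$, where both entries of $\mathbf e'$ are at most $e_0$. This contradicts \eqref{eqn:null}.
\end{proof}

\section{Valuations with prescribed fractional orders}
We keep the notation fixed at the start of Section \ref{sec:discs}, and we identify Weil divisors on $X^-$, $Z$ and $X^+$. For an integral valuation $v$, let $v^\pm(G)$ be the order of $G$ computed on $X^\pm$. For $\theta\in[0,1]$ put
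\[
v_\theta=(1-\theta)v^-+\theta v^+,\qquad A_\theta=(1-\theta)A_{X^-}+\theta A_{X^+}.
\]
The goal of this section is the following theorem.

\begin{theorem}\label{thm:fractional}
Let $G^1,\dots,G^l$ be integral Weil divisors, $\xi\in\mbR$ and $\eta>0$. Then there are an integral valuation $v$ and a number $\theta\in[0,1]$ such that $A_\theta(v)\le n+2$ and
\[
\operatorname{dist}\big(v_\theta(G^j)-\xi\,(G^j\cdot C),\ \mbZ\big)<\eta\qquad\text{for }j=1,\dots,l .
\]
\end{theorem}

Fix an integral divisor $D_0$ with $D_0\cdot C<0$. By Definition \ref{def:basic}(iii), for every $G$ the divisor
\begin{equation}\label{eqn:descent}
G-\frac{G\cdot C}{D_0\cdot C}\,D_0\quad\text{is $\mbQ$-Cartier on }Z ,
\end{equation}
and $\pm D_0$ is ample over $Z$ on $X^\pm$. Replace $Z$ by an affine neighborhood of $z$ on which $K_Z$ and the $G^j$ are $\mbQ$-linearly equivalent to multiples of $D_0$. Fix $r_0>0$ such that $\pm r_0D_0$ is Cartier and globally generated on $X^\pm$.

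\subsection{Gluing the discs}
Put
\[
S_L=O[[u_1,u_2]]/(u_1u_2-\pi^L),\qquad S_\infty=O[[u_1,u_2]]/(u_1u_2).
\]
These rings have the same special fiber. Its branches are $\beta_1=\{\pi=u_2=0\}$ and $\beta_2=\{\pi=u_1=0\}$. For finite $L$ the ring $S_L$ is normal, $\Div\pi=\beta_1+\beta_2$ and $\Div u_2=L\beta_1$.

\begin{lemma}\label{lem:annulus}
There is a number $\kappa\ne0$ such that $\kappa(G\cdot C)\in\mbZ$ for every integral divisor $G$, and such that the following holds for all $L\gg0$. There is a morphism $\gamma_L:\Spec S_L\to Z$ which maps the punctured spectrum into $U$, and on the punctured spectrum
\[
\gamma_L^*\mcO_Z(G)\cong\mcO\big(\kappa(G\cdot C)\,\beta_1\big)\qquad\text{for }G=D_0,G^1,\dots,G^l .
\]
\end{lemma}

\begin{proof}
The discs $\gamma^-(u_1)$ and $\gamma^+(u_2)$ of Proposition \ref{pro:discs} glue to a morphism $\gamma_\infty:\Spec S_\infty\to Z$. Since $\Spec S_\infty[1/\pi]$ is mapped into $U$, we have $\pi^h\in\mathfrak h(\gamma_\infty)S_\infty$ for some $h$, in the notation of Lemma \ref{lem:elkik}. Lift the coordinates of $\gamma_\infty$ to $O[[u_1,u_2]]$ and apply that lemma to their images in $S_L$. For $L\gg0$ we obtain $\gamma_L$ with
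\[
\gamma_L=\gamma_\infty\quad\text{on }\ S_L/\pi^{L-h}=S_\infty/\pi^{L-h}.
\]
In particular $\pi^h\in\mathfrak h(\gamma_L)S_L$, and the punctured spectrum is mapped into $U$.

Let $G$ be an integral divisor. The scheme $\Spec S_\infty[1/\pi]$ is a union of two spectra of principal ideal domains meeting in one point. So $\gamma_\infty^*\mcO_Z(G)$ has a nowhere vanishing section $\sigma$ on it. Let $a_i$ be the order of $\sigma$ along $\beta_i$. Every unit of $S_\infty[1/\pi]$ is a power of $\pi$ times a unit of $S_\infty$. Hence $a(G)=a_1-a_2\in\mbZ$ does not depend on $\sigma$. It is additive in $G$, and it vanishes if $G$ is $\mbQ$-Cartier on $Z$. By \eqref{eqn:descent}, $a(G)=\kappa(G\cdot C)$ for some $\kappa$.

To see that $\kappa\ne0$, choose $g^\pm\in H^0(Z,\mcO_Z(\pm r_0D_0))$ generating $\mcO_{X^\pm}(\pm r_0D_0)$ along $\gamma^\pm$. The regular function $g^-g^+$ vanishes at $z$, because $r_0D_0$ is not Cartier there. So its value $c\in O$ at the common center of the discs is a nonzero element of $\pi O$. We may take $\sigma=c/g^-$ on the first disc and $\sigma=g^+$ on the second. Thus $a(r_0D_0)=\ord_\pi c>0$.

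Now let $G$ be one of the listed divisors. Let $g_i$ and $g_j'$ be generators of $\mcO_Z(G)$ and $\mcO_Z(-G)$. After multiplying $\sigma$ by a power of $\pi$, we can write
\[
\sigma=\sum c_i\,\gamma_\infty^*g_i,\qquad \pi^N\sigma^{-1}=\sum c_j'\,\gamma_\infty^*g_j'
\]
for some $N$ and some $c_i,c_j'\in O[[u_1,u_2]]$. The same expressions with $\gamma_L$ in place of $\gamma_\infty$ define sections $\sigma_L$ and $\sigma_L'$. The products $g_ig_j'$ are regular functions on $Z$. So $\sigma_L\sigma_L'\equiv\pi^N\bmod\pi^{L-h}$, and for $L\gg0$ the section $\sigma_L$ has no zeros on $\Spec S_L[1/\pi]$. Its order along $\beta_i$ is the least order of the functions $\sigma_L\cdot\gamma_L^*g_j'$. By the same congruence this order is $a_i$ for $L\gg0$. Hence $\Div\sigma_L=a_1\beta_1+a_2\beta_2\sim a(G)\beta_1$.
\end{proof}

\subsection{The cone over the flip}
For $L\ge1$ let
\[
Y=\Spec\bigoplus_{j\in\mbZ}H^0(Z,\mcO_Z(jLD_0)).
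\]
The ring is finitely generated, since its two halves are section rings of relatively ample divisors on $X^\pm$. The preimage $Y^\circ$ of $U$ is a $\mathbb G_m$-torsor over $U$ with the same ring of functions as $Y$. So $Y$ is normal of dimension $n+1$, and $Y\setminus Y^\circ$ has codimension at least $2$.

Write $G_Y$ for the pullback of a Weil divisor $G$. Since $(LD_0)_Y\sim0$, every $G_Y$ is $\mbQ$-Cartier by \eqref{eqn:descent}, and $G^j_Y\sim_\mbQ0$. Write $k(Y)=k(Z)(u)$, with $u$ homogeneous of degree $1$. If $\omega$ is a rational top form on $Z$, then $\omega_Y=\omega\wedge du/u$ has divisor $(\Div\omega)_Y$. Thus $K_Y\sim_\mbQ0$.

\begin{lemma}\label{lem:cone}
Let $w$ be an integral valuation centered on $Y$. Then $v=w|_{k(Z)}$ is an integral valuation, and there is a $\theta\in[0,1]$ such that
\[
w(G_Y)=v_\theta(G)\ \text{ for all }G,\qquad A_\theta(v)\le A_Y(w).
\]
Moreover, $Y$ is klt.
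\end{lemma}

\begin{proof}
The restriction of a divisorial valuation to a subfield is divisorial or trivial. Let $g^\pm$ run through the nonzero rational functions with $\Div g^\pm\pm r_0D_0\ge0$. By global generation,
\[
r_0v^+(D_0)=-\min v(g^+),\qquad r_0v^-(D_0)=\min v(g^-).
\]
The divisors $\Div g^\pm\pm r_0D_0$ remain effective on $Y$, so $v^+(D_0)\le w((D_0)_Y)\le v^-(D_0)$. Choose $\theta$ so that the required equality holds for $D_0$. It holds trivially for $\mbQ$-Cartier divisors on $Z$, hence for all $G$ by \eqref{eqn:descent}.

Suppose that $v=q\ord_E$. Let $Z'$ be a small smooth neighborhood of the generic point of $E$ in a model of $k(Z)$. Then $w$ has a center on $Z'\times\mathbb P^1_u$. On this variety $\omega_Y$ is a logarithmic top form for the simple normal crossing divisor $E+\{u=0\}+\{u=\infty\}$, multiplied by the $(1+\ord_E\omega)$-th power of an equation of $E$. Hence $A_{\omega_Y}(w)\ge A_\omega(v)$, and
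\[
A_Y(w)\ge A_\omega(v)-v_\theta(\Div\omega)=A_\theta(v)>0 .
\]
If $v$ is trivial, then $A_\theta(v)=0$ and the center of $w$ lies in the smooth open set $Y^\circ$. Both remaining assertions follow.
\end{proof}

\subsection{Breaking the annulus}

\begin{proof}[Proof of Theorem \ref{thm:fractional}]
Take $L\gg0$ and an integer $b$ with $|\xi+b\kappa/L|\le|\kappa|/L$. Since $\kappa(G^j\cdot C)\in\mbZ$, we may change $b$ by a multiple of $L$ and assume that $b>0$. By Lemma \ref{lem:cone}, it suffices to find an integral valuation $w$ centered on $Y$ such that
\begin{equation}\label{eqn:goal}
A_Y(w)\le n+2,\qquad w(G^j_Y)\equiv-\frac{b\kappa}{L}(G^j\cdot C)\mod\mbZ\quad\text{for all }j .
\end{equation}

Compose $\gamma_L$ with the endomorphism of $\Spec S_L$ that raises $u_1,u_2$ and $\pi$ to the $b$-th power. This multiplies the classes in Lemma \ref{lem:annulus} by $b$. The pullback of $LD_0$ is trivial, as $L\beta_1\sim0$. So the composite lifts to $Y^\circ$ over the punctured spectrum. By normality the lift extends to a morphism $\gamma:\Spec S_L\to Y$.

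Changing $G^j$ by a linear equivalence does not affect \eqref{eqn:goal}. We may therefore assume that $G^j$ is effective and misses the images of the generic points of $\beta_1$ and $\beta_2$. Write $rG^j_Y=\Div\vphi_j$, with $r>0$.

For a nonzero rational function $\psi$ on $\Spec S_L$ of order $a$ along $\beta_1$, let $\wind\psi\in\mbZ$ be the order in $u_1$ of $(\psi/\pi^a)|_{\beta_1}$. This is a homomorphism which vanishes on units, and $\wind u_2=-1$. Put $m_j=b\kappa(G^j\cdot C)$. Then $\gamma^*G^j_Y=m_j\beta_1+\Div\psi_j$ for some $\psi_j$. So $\gamma^*\vphi_j^L$ is a unit times $u_2^{rm_j}\psi_j^{rL}$, and
\begin{equation}\label{eqn:wind}
\frac1r\ord_{u_1}\big(\gamma^*\vphi_j|_{\beta_1}\big)\equiv-\frac{m_j}{L}\mod\mbZ .
\end{equation}

Now apply Section \ref{sec:model} to the $(n+1)$-fold $Y$, with
\[
T=\Spec k[\epsilon],\qquad\mcA=k[\epsilon][u_1,u_2]/(u_1u_2-\epsilon),\qquad t=u_1+u_2,\qquad\delta=1 .
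\]
Choose the equations so that $J$ vanishes on every $G^j_Y$, but not at the images of the generic points of $\beta_1$ and $\beta_2$. Then $\gamma$ is a formal curve over $O$ with $\epsilon=\pi^L$. Its generic point lies in $M^\circ$. Let $\gamma_0\in\overline{M^\circ}$ be its closed point. By Proposition \ref{pro:lower} and Krull's principal ideal theorem, there is an irreducible closed set
\[
\gamma_0\in V\subseteq\overline{M^\circ}\cap\{\epsilon=0\},\qquad\dim V\ge\chi .
\]
Apply Proposition \ref{pro:upper} to $V$. Let $w$ be the valuation attached to the branch of the $u_1$-axis at the node. Then $A_Y(w)\le n+2$.

It remains to check the congruence in \eqref{eqn:goal}. Apply Lemma \ref{lem:flat} to the algebra $\mcA/(u_2)$ over $V$. It shows that the total order of $\vphi_j$ on the $u_1$-axis, summed over the roots of $P$, is constant on $V$. At $\gamma_0$ the only root is $t=0$, so this total is the order in \eqref{eqn:wind}. At any point of $V$, the orders away from the node are divisible by $r$, by Lemma \ref{lem:orders}(3). Hence $w(G^j_Y)=w(\vphi_j)/r\equiv-m_j/L$ modulo $\mbZ$.
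\end{proof}

\part{Termination}

\section{Limits of asymptotic orders}
The two results of this section are characteristic $p$ counterparts of \cite[\S3]{HWa26}. Let $W\to X$ be a resolution of a projective $\mbQ$-factorial variety. Let $H$ be an ample $\mbR$-divisor and $D$ a pseudo-effective $\mbR$-divisor on $X$. For an integral valuation $v$ and $a>0$ put
\[
\sigma_v(a)=\inf\{v(G):0\le G\sim_\mbR D+aH\}.
\]
This is non-increasing in $a$. Put $\sigma_v(0)=\lim_{a\to0^+}\sigma_v(a)$.

\begin{lemma}\label{lem:ideals}
For every integer $m\ge1$ there are a nonzero ideal $I_m\subseteq\mcO_W$ and a number $a_m>0$ such that, for all integral valuations $v$,
\[
m\sigma_v(0)-A_W(v)\le v(I_m)\le m\sigma_v(a_m).
\]
\end{lemma}

\begin{proof}
For $0<a\le1$, let $I(a)$ be the sum of the test ideals of the pullbacks to $W$ of the divisors $mG$, where $0\le G\sim_\mbR D+a'H$ and $0<a'\le a$. By (T1),
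\[
m\sigma_v(a)-A_W(v)\le v(I(a))\le m\sigma_v(a).
\]
By (T3), there is one Cartier divisor $N$ such that all the sheaves $I(a)\otimes\mcO_W(N)$ are globally generated. The ideals $I(a)$ shrink as $a$ decreases, and $H^0(W,\mcO_W(N))$ is finite-dimensional. So $I(a)$ equals a fixed ideal $I_m$ for all $a\le a_m$, for some $a_m>0$. Let $a\to0$ in the first inequality and take $a=a_m$ in the second.
\end{proof}

\begin{lemma}\label{lem:countable}Fix $c>0$. Consider the sequences of integers $(b_m)_{m\ge1}$ with the following property: for every $j$ there is an integral valuation $v$ with $A_W(v)\le c$ and $v(I_m)=b_m$ for all $m\le j$. There are only countably many such sequences.
\end{lemma}

\begin{proof}
Every integral valuation $v$ is the order along the generic arc of an irreducible closed cylinder of codimension $A_W(v)$ in the arc space of $W$; see \cite{Zhu17}. So for a sequence as in the statement, the cylinders
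\[
\Sigma_j=\{\alpha:\ord_\alpha I_m=b_m\text{ for }m\le j\}
\]
have codimension at most $c$. They decrease with $j$, so their codimension is eventually constant. From then on, the irreducible components of $\overline{\Sigma_j}$ of that codimension form a decreasing sequence of non-empty finite sets. Thus one component $\Sigma$ is common to all $j\gg0$, and $b_m$ is the order of $I_m$ along the generic arc of $\Sigma$ for every $m$. There are only countably many possibilities for $\Sigma$, because it is a component of a cylinder determined by finitely many integers.
\end{proof}

\section{Proof of termination with scaling}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(1) Suppose that the scaling numbers take infinitely many values. Put $\lambda=\lim\lambda_i$ and $D=K_X+B+\lambda H$. Then $\lambda_i>\lambda$ for all $i$, and so
\begin{equation}\label{eqn:negative}
D_i\cdot R_i<0 .
\end{equation}
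For $i\gg0$ the $i$-th step is a flip. Let $C_i$ be a flipping curve. Let $W$ and $\ve$ be as in Lemma \ref{lem:uniform}, and put $n=\dim X$ and $c=(n+2)/\ve$.

\medskip
\textbf{Step 1:} \emph{Linear forms attached to valuations.}
For an integral valuation $v$ and an $\mbR$-divisor $G$ on $X$, put $\ell_{i,v}(G)=v(G)-v(G_i)$. This linear form vanishes on principal divisors, and $\ell_{i,v}(G)\le v(G)$ if $G\ge0$. Hence it is non-positive on ample divisors.

The first $i+1$ steps are non-positive for $K_X+B+\lambda_iH$, and this divisor is nef on $X_i$ and on $X_{i+1}$. So on a common normal projective model its pullback is a nef divisor plus an effective divisor $E$, where
\[
v(E)=\ell_{i,v}(K_X+B+\lambda_iH)=\ell_{i+1,v}(K_X+B+\lambda_iH).
\]
In particular $D$ is pseudo-effective. A nef and big divisor has effective representatives of arbitrarily small order along $v$. Therefore $\sigma_v(a)\le v(E)$ for all $a>\lambda_i-\lambda$.

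Let $\ell=(1-\theta)\ell_{i,v}+\theta\ell_{i+1,v}$ with $\theta\in[0,1]$. We have $\ell(H)\le0$, and $\ell(D+aH)\le\sigma_v(a)$ for all $a>0$. It follows that
\[
\sigma_v(a)\le\ell(K_X+B+\lambda_iH)\le\ell(D)\le\sigma_v(0)\qquad\text{for }a>\lambda_i-\lambda .
\]
By Lemma \ref{lem:ideals},
\begin{equation}\label{eqn:approx}
\Big|\ell(D)-\frac{v(I_m)}m\Big|\le\frac{A_W(v)}m\qquad\text{whenever }\lambda_i-\lambda<a_m .
\end{equation}

Call $(v,\ell)$ \emph{$i$-admissible} if $A_\theta(v)\le n+2$ for the flip $X_i\bir X_{i+1}$. In that case
\begin{equation}\label{eqn:admissible}
A_{X,B}(v)+\ell(K_X+B)+v_\theta(B_i)=A_\theta(v)\le n+2 .
\end{equation}
The three terms on the left are non-negative. In particular $A_W(v)\le c$.

Let $(v_i,\ell_i)$ be $i$-admissible along an infinite set of indices, and suppose that $\ell_i(D)$ converges. By \eqref{eqn:approx}, $v_i(I_m)$ is bounded for each $m$. On a diagonal subsequence it is eventually equal to an integer $b_m$. The sequence $(b_m)$ is as in Lemma \ref{lem:countable}, and $\lim\ell_i(D)=\lim b_m/m$. Thus \emph{all such limits lie in one countable set} $\mathcal E\subset\mbR$.

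\medskip
\textbf{Step 2:} \emph{Boundedness.}
We claim that $D=\sum_{j=1}^ld_jG^j$, for real numbers $d_j$ and Cartier divisors $G^j$ on $X$, such that the numbers $\ell(G^j)$ are bounded over all $i$ and all $i$-admissible $(v,\ell)$.

\textbf{Case I:} $\lambda=0$. Take for the $G^j$ Cartier multiples of $K_X$ and of the components of $B$. For a component $S$ of $B$, the number $v_\theta(S_i)\ge0$ is bounded by \eqref{eqn:admissible}. The number $v(S)\ge0$ is bounded by (T2), since $A_W(v)\le c$. So $\ell(S)$ is bounded. As $\ell(K_X+B)$ is bounded, so is $\ell(K_X)$.

\textbf{Case II:} $\lambda>0$. From $\ell(K_X+B+\lambda_iH)\ge0$ and \eqref{eqn:admissible} we get $0\le-\ell(H)\le(n+2)/\lambda$. For any divisor $G$, choose $a>0$ so that $H\pm aG$ are ample. Then $a|\ell(G)|\le-\ell(H)$. So any expression of $D$ in terms of Cartier divisors will do.

\medskip
\textbf{Step 3:} \emph{The contradiction.}
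We identify $\ell$ with the vector $(\ell(G^j))_j\in\mbR^l$, and we write $\langle D,x\rangle=\sum d_jx_j$ for $x\in\mbR^l$. Put $\mathbf c_i=(G^j_i\cdot C_i)_j\in\mbQ^l$. By \eqref{eqn:negative}, $\langle D,\mathbf c_i\rangle\ne0$. Let $\mathbb T_i$ be the image of the line $\mbR\mathbf c_i$ in $(\mbR/\mbZ)^l$, which is a closed subgroup.

Pass to a subsequence along which the $\mathbb T_i$ converge in the Hausdorff metric. The limit $\mathbb T$ is a closed subgroup. The Lie group $(\mbR/\mbZ)^l/\mathbb T$ has no small subgroups, so $\mathbb T_{i_0}\subseteq\mathbb T$ for some $i_0$.

Let $\xi\in\mbR$ be arbitrary. The image of $\xi\mathbf c_{i_0}$ lies in $\mathbb T$, so it is a limit of points of the $\mathbb T_i$. By Lemma \ref{lem:uniform}, Theorem \ref{thm:fractional} applies to each of our flips. Since the $G^j$ are Cartier on $X$, we have $\ell(G^j)\equiv-v_\theta(G^j_i)$ modulo $\mbZ$. We therefore obtain $i$-admissible pairs $(v_i,\ell_i)$ such that
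\[
\ell_i\longrightarrow\xi\mathbf c_{i_0}\quad\text{in }(\mbR/\mbZ)^l .
\]
By Step 2, a subsequence of the $\ell_i$ converges in $\mbR^l$, necessarily to a point of $\xi\mathbf c_{i_0}+\mbZ^l$. By Step 1,
\[
\xi\,\langle D,\mathbf c_{i_0}\rangle\in\mathcal E+\langle D,\mbZ^l\rangle .
\]
The set on the right is countable and independent of $\xi$, whereas $\langle D,\mathbf c_{i_0}\rangle\ne0$. This contradiction proves (1).

\medskip
(2) Numerically trivial divisors remain numerically trivial along the MMP. So each ray $R_i$ defines a rational linear form $\gamma_i:G\mapsto G_i\cdot C_i$ on $N^1(X)_\mbR$, where $C_i$ is a curve in $R_i$. For two non-proportional rational linear forms $\gamma,\gamma'$ that are negative on $K_X+B$, consider the hyperplane
\[
\gamma(K_X+B)\,\gamma'-\gamma'(K_X+B)\,\gamma=0 .
\]
Let $H$ avoid these countably many hyperplanes.

Suppose that the $i$-th step is a flip and that $\lambda_i=\lambda_{i+1}$. Then $\gamma_i$ and $\gamma_{i+1}$ both vanish on $K_X+B+\lambda_iH$. By the choice of $H$, they are positive multiples of each other. Now take a divisor $G$ on $X$ with $G_{i+1}$ ample. Then $\gamma_{i+1}(G)>0$. On the other hand $\gamma_i(G)<0$, because $G_{i+1}$ is positive on the flipped curves. This is impossible.

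So the scaling number drops after every flip. There are only finitely many divisorial contractions, and by (1) the MMP terminates.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Choose a sufficiently ample $\mbR$-divisor $H$ with very general class, and run the $(K_X+B)$-MMP with scaling of $H$. By Theorem \ref{thm:main}(2) it stops. On the last model, either the log canonical divisor is nef or the next contraction is a Mori fiber space.
\end{proof}

\end{document}
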